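\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ef}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title{\bf Size exponents for the finite trees of the\\ supercritical arboreal gas on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in the low-temperature arboreal gas on $\Z^d$, the probability that the tree of the origin is finite and has at least $n$ vertices decays with exponent $1/3$ when $d=3$, and with exponent $1/2$ when $d\ge4$. The bounds match up to constants for $d\ge5$, and up to powers of $\log n$ for $d=3,4$. A lower bound of order $n^{-1/2}$ holds at every temperature at which infinite trees are present. The exponent $1/2$ comes from a second moment analysis of Morris's conductance martingale, of the kind J\'arai, Ruszel and Saada used for sandpiles on Galton--Watson trees.

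\noindent\textbf{Subclass:} 60K35, 82B20
\end{abstract}

\section{Introduction and results}

The arboreal gas on a finite graph is the random spanning forest $F$ chosen with probability proportional to $\beta^{|F|}$, where $\beta>0$ and $|F|$ is the number of edges. It is bond percolation conditioned to have no cycles, and it is also a $q\to0$ limit of the random cluster model. As $\beta\to\infty$ it becomes the uniform spanning tree. See \cite{BH} for a survey.

On $\Z^2$ there are no infinite trees for any $\beta$ \cite{BCHS}. For $d\ge3$, Bauerschmidt, Crawford and Helmuth \cite{BCH} proved by a renormalization group analysis that infinite trees appear when $\beta$ is large. Halberstam and Hutchcroft \cite{HH} developed a theory of Gibbs measures for the model, and proved that in the translation-invariant case the infinite trees are one-ended.

Unlike percolation, the arboreal gas is expected to remain critical in its supercritical phase: the sizes of the \emph{finite} trees should follow a power law without any tuning of $\beta$. This is understood in two exactly solvable cases. On the complete graph the trees other than the giant behave as they do at criticality \cite{LuP,MY}. On wired regular trees the finite components are distributed as critical percolation clusters \cite{Ea,RX}, so their size has a tail of order $n^{-1/2}$. On $\Z^d$, it is shown in \cite{BCH} that for large $\beta$ the truncated two-point function decays like $|x|^{2-d}$, and simulations in three dimensions indicate a power law for the sizes \cite{CSD}. The two-point function does not determine the size distribution, and to our knowledge the size exponent was not known in any dimension.

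In this paper we find that exponent, for large $\beta$, in every dimension $d\ge3$. Our starting point is the idea of J\'arai, Ruszel and Saada \cite{JRS}. They explore a component of a spanning forest edge by edge and follow its effective conductance to infinity, which is a martingale \cite{M,LMS}. If a positive fraction of the steps have variance bounded below, the size of the component has a tail of order $n^{-1/2}$. On a Galton--Watson tree, anchored isoperimetry supplies these steps. On $\Z^d$ we find them in a different way: they come from the edges joining the finite tree to the infinite ones. Such edges are a positive fraction of all edges when $d\ge5$, and at least an inverse polylogarithmic fraction when $d=4$. In three dimensions the exponent is different, and we obtain it from capacity estimates.

For the uniform spanning forest, tail exponents of the analogous finite components were found by Hutchcroft \cite{H} in high dimensions and by Li, Liu and Shiraishi \cite{LLS} on $\Z^3$. Those works use interlacements, Wilson's algorithm and estimates for loop-erased walk on a fixed graph. Here the graph spanned by the infinite trees is random, with slowly decaying correlations and no known monotonicity. We control it through a random electrical network, with estimates that are uniform in the boundary condition.

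Following \cite{HH}, a \emph{Gibbs measure} is a weak limit of arboreal gases on finite subgraphs exhausting $\Z^d$, with arbitrary and possibly random boundary conditions. A boundary condition is a partition of the boundary vertices, whose classes are identified. Subsequential limits on tori are translation-invariant Gibbs measures. We write $T_x$ for the vertex set of the tree containing $x$, and $o$ for the origin.

\begin{theorem}\label{thm:main}
Let $d\ge3$. There exists $\beta_0=\beta_0(d)$ such that for every $\beta\ge\beta_0$ there are $c,C\in(0,\infty)$ with the following property. For every translation-invariant Gibbs measure $\Prob$ and all $n\ge2$,
\begin{align*}
c\,n^{-1/3}(\log n)^{-1}&\le \Prob[\,n\le|T_o|<\infty\,]\le C\,n^{-1/3}(\log n)^{2} &&\text{if } d=3,\\
c\,n^{-1/2}&\le \Prob[\,n\le|T_o|<\infty\,]\le C\,n^{-1/2}(\log n)^{9} &&\text{if } d=4,\\
c\,n^{-1/2}&\le \Prob[\,n\le|T_o|<\infty\,]\le C\,n^{-1/2} &&\text{if } d\ge5.
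\end{align*}
For $d\ge4$ the upper bounds hold for all Gibbs measures.
\end{theorem}

We also have a lower bound that is valid throughout the supercritical phase.

\begin{theorem}\label{thm:all}
Let $d\ge3$ and $\beta>0$. For every translation-invariant Gibbs measure $\Prob$ and all $n\ge1$,
\[
\Prob[\,n\le|T_o|<\infty\,]\ \ge\ \frac{\Prob[\,|T_o|=\infty\,]}{5\beta(2d)^{3/2}}\;n^{-1/2}.
\]
\end{theorem}

We do not prove upper bounds for all supercritical $\beta$, and we have not optimized the powers of $\log n$.

In Section \ref{sec:prelim} we introduce the wired gas, its electrical network and the conductance martingale. Sections \ref{sec:ub} and \ref{sec:lb} contain upper and lower bounds for the wired gas. In Section \ref{sec:gibbs} we pass to Gibbs measures, and in Section \ref{sec:three} we treat $d=3$.

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $d\ge3$. We write $|x|$ for the supremum norm, $Q(x,r)=\{y\in\Z^d:|y-x|\le r\}$, $Q_r=Q(o,r)$, and $\Gamma(x)=(1+|x|)^{2-d}$. The standard inner product is $(\cdot,\cdot)$, and $\dist$ is graph distance. Constants $c,C$ depend only on $d$ and $\beta$, and may change from line to line. For electrical networks and uniform spanning trees we refer to \cite{LP}.

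\subsection{The wired arboreal gas}

A \emph{wired set} is a set $W\subset\Z^d$ whose complement $V$ is finite. Let $\fF_W$ consist of the sets $F$ of edges meeting $V$ that contain no cycle and no path between two distinct vertices of $W$. Put
\[
Z_W=\sum_{F\in\fF_W}\beta^{|F|},\qquad \Prob_W[F]=\beta^{|F|}/Z_W ,
\]
and write $\E_W$ for the expectation. We write $x\conn y$ if $x=y$ or a path of $F$ joins $x$ to $y$; the vertices of $W$ are not identified for this purpose. Let $I=\{x:x\conn W\}$. A tree disjoint from $I$ is called \emph{unrooted}. We set
\[
\cT=\begin{cases}T_o&\text{if }o\notin I,\\ \emptyset&\text{if }o\in I,\end{cases}
\qquad \partial\cT=\{\text{edges of $\Z^d$ between $\cT$ and $I$}\}.
\]

For $K\supset W$, let $F_K$ be the set of edges lying on paths of $F$ between distinct vertices of $K$. The \emph{hull} $\overline K$ is the union of $K$ and the endpoints of these edges.

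\begin{lemma}\label{lem:hull}
Under $\Prob_W$, conditionally on $F_K$, the forest $F\setminus F_K$ has law $\Prob_{\overline K}$.
\end{lemma}

\begin{proof}
A minimal path of $F\setminus F_K$ between two vertices of $\overline K$ would either close a cycle with $F_K$, or extend through $F_K$ to a path between two vertices of $K$. Both are impossible, so $F\setminus F_K\in\fF_{\overline K}$. Conversely, each component of an element of $\fF_{\overline K}$ contains at most one vertex of $\overline K$. Adding such an element to $F_K$ therefore creates no cycle and no new path between vertices of $K$. Finally, the weights multiply.
\end{proof}

\subsection{A random electrical network}

\subsubsection{The representation}

We use the $\mathbb H^{2|4}$ representation of the arboreal gas from \cite{BCHS}, written in terms of the random potential of Sabot, Tarr\`es and Zeng \cite{STZ,SZ}. The one-vertex integration below follows \cite{SZ,LW}. We include the short derivation, since we need several identities.

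Fix a wired set $W$. For $x\in V$ let $\eta_x$ be $\beta$ times the number of neighbours of $x$ in $W$. For $b\in\mathbb R^V$, let $H$ be the matrix on $V$ with $H(x,x)=b_x$, with $H(x,y)=-\beta$ for $x\sim y$, and with all other entries zero. Let $H_A$ be its restriction to $A\subset V$. On the set where $H$ is positive definite, define
\[
q_W(db)=\frac{e^{-\Phi_W(b)/2}}{(2\pi)^{|V|/2}\sqrt{\det H}}\,db,
\qquad \Phi_W(b)=(\one,H\one)-2(\one,\eta)+(\eta,H^{-1}\eta).
\]
On this set $H^{-1}$ has nonnegative entries, and $\psi:=H^{-1}\eta$ is strictly positive. We put $\psi=1$ on $W$, so that
\begin{equation}\label{e:psi}
b_x\psi_x=\beta\sum_{y\sim x}\psi_y,\qquad x\in V.
\end{equation}

Fix $x\in V$. Let $H'=H_{V\setminus\{x\}}$, let $k(y)=\beta\one_{y\sim x}$ for $y\in V\setminus\{x\}$, and put
\[
D=b_x-(k,H'^{-1}k),\qquad \omega=\eta_x+(k,H'^{-1}\eta)>0 .
\]
Then $H$ is positive definite if and only if $H'$ is and $D>0$. The Schur complement formula gives
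\[
\det H=D\det H',\qquad H^{-1}(x,x)=\frac1D,\qquad \psi_x=\frac\omega D,\qquad
\Phi_W=\Phi_{W\cup\{x\}}+\frac{(D-\omega)^2}{D}.
\]
Consequently
\begin{equation}\label{e:split}
q_W(db)=q_{W\cup\{x\}}(db_{V\setminus\{x\}})\,\frac{e^{-(D-\omega)^2/(2D)}}{\sqrt{2\pi D}}\,dD .
\end{equation}
The last factor is the reciprocal inverse Gaussian probability density on $(0,\infty)$, and its mean is $1+\omega$. Thus $q_W$ is a probability measure, and its marginal on $V\setminus A$ is $q_{W\cup A}$.

\begin{lemma}\label{lem:rep}
We have $\int\det H\,dq_W=Z_W$. If $\Ef_W$ denotes expectation under the probability measure $Z_W^{-1}\det H\,dq_W$, then
\begin{equation}\label{e:two}
\Prob_W[\,x\conn y,\ x\notin I\,]=\Ef_W\big[H^{-1}(x,y)\big],\qquad x,y\in V.
\end{equation}
\end{lemma}

\begin{proof}
Expanding the cofactor gives
\begin{equation}\label{e:cof}
\det H\cdot H^{-1}(x,y)=\sum_{\gamma:x\to y}\beta^{|\gamma|}\det H_{V\setminus\gamma},
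\end{equation}
where $\gamma$ ranges over self-avoiding paths in $V$ and $|\gamma|$ counts edges. We prove the first claim by induction on $|V|$. Using \eqref{e:split}, then \eqref{e:cof} for $H'$, and then the induction hypothesis,
\[
\int\det H\,dq_W=\int(1+\omega)\det H'\,dq_{W\cup\{x\}}
=Z_{W\cup\{x\}}+\sum_{\gamma:x\to W}\beta^{|\gamma|}Z_{W\cup\gamma}.
\]
Here the paths are self-avoiding and end at their first visit to $W$. The two terms are the total weights of $\{x\notin I\}$ and $\{x\in I\}$, so they add up to $Z_W$. Integrating \eqref{e:cof} now gives $\sum_{\gamma:x\to y}\beta^{|\gamma|}Z_{W\cup\gamma}$, which is the total weight of the event in \eqref{e:two}.
\end{proof}

Give the edge $e=yz$ the conductance $c(e)=\psi_y\psi_z$, and write $\cE(f)=\sum_e c(e)|\nabla f(e)|^2$. Let $G$ be the inverse of the Laplacian of this network on $V$, with zero boundary values on $W$, and extend $G$ by zero. By \eqref{e:psi}, for $f$ vanishing on $W$ and $x,y\in V$,
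\begin{equation}\label{e:gauge}
(\psi f,H\psi f)=\beta\,\cE(f),\qquad H^{-1}(x,y)=\beta^{-1}\psi_x\psi_y\,G(x,y).
\end{equation}
For $A\subset W$, let $f_A$ be the function that is harmonic on $V$ and equals $\one_A$ on $W$. Removing the last edge of the path from $x\in V$ to $A$, and using \eqref{e:two} and \eqref{e:gauge}, we get
\begin{equation}\label{e:hit}
\Prob_W[\,x\conn A\,]=\sum_{a\in A}\sum_{y\sim a}\Ef_W\big[\psi_x\psi_yG(x,y)\big]=\Ef_W\big[\psi_xf_A(x)\big].
\end{equation}
The two outer expressions also agree for $x\in W$.

We will use Thomson's principle in the following form. If the flow $j$ has divergence $\rho$ at every vertex of $V$, then
\begin{equation}\label{e:thomson}
(\rho,G\rho)\le\sum_e j(e)^2/c(e).
\end{equation}

\subsubsection{Moments of the conductances}

Disertori, Spencer and Zirnbauer \cite{DSZ} combined Ward identities with resistance bounds in a multiscale analysis of a related sigma model. For our purposes one identity is enough. Let $g_0<\infty$ be the effective resistance from $o$ to infinity in $\Z^d$ with unit conductances.

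\begin{lemma}\label{lem:mom}
Let $m\ge2$ be even and $\beta\ge(4m+2)g_0$. For all wired sets $W$ and all $x$,
\[
\Ef_W\big[\psi_x^{\pm m}\big]\le2^{m/2}\qquad\text{and}\qquad \Prob_W[\,x\in I\,]=\Ef_W[\psi_x]\ge1/2 .
\]
\end{lemma}

\begin{proof}
Let $a_m=\max_{x\in\Z^d}\Ef_W[\psi_x^{-m}]\ge1$. We first check that it is finite. By \eqref{e:psi}, $\psi_x^{-1}$ is at most the product of $b_z/\beta$ along a path from $x$ to $W$. Also $\det H\le\prod_z b_z$, and each $b_z$ has all moments under $q_W$, by the description of the marginals.

Let $x\in V$. By \eqref{e:split}, given $(b_y)_{y\ne x}$, the variable $t=\log\psi_x$ has density proportional to $\exp(-\omega\cosh t-3t/2)$. The substitution $t\mapsto-t$ shows that
\begin{equation}\label{e:sym}
\Ef_W[\psi_x^{m+3}]=\Ef_W[\psi_x^{-m}].
\end{equation}
The derivative of $\exp(-\omega\cosh t-(m+\frac12)t)$ integrates to zero. Since $1/(\omega\psi_x)=G(x,x)/\beta$ by \eqref{e:gauge}, this gives
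\[
\Ef_W[\psi_x^{-m}]=\Ef_W[\psi_x^{2-m}]+\frac{2m+1}{\beta}\,\Ef_W\big[\psi_x^{2-m}\,G(x,x)\big].
\]
Let $j$ be the unit current from $x$ to infinity for unit conductances. By \eqref{e:thomson} and H\"older's inequality, the last expectation is at most
\[
\sum_{e=yz}j(e)^2\,\Ef_W\big[\psi_x^{2-m}\psi_y^{-1}\psi_z^{-1}\big]\le g_0\,a_m .
\]
Hence $a_m\le a_{m-2}+a_m/2$, and $a_m\le2^{m/2}$ by induction. The positive moments are bounded by \eqref{e:sym}. The last claim follows from \eqref{e:hit} with $A=W$, since $\Ef_W[\psi_x]\ge a_2^{-1/2}$ by Jensen's inequality.
\end{proof}

\subsubsection{The Green's function}

The next lemma is Moser's mean value inequality for degenerate conductances, in the spirit of \cite{ADS}. We prove the version that we need.

\begin{lemma}\label{lem:moser}
There is $\kappa=\kappa(d)$ such that the following holds. Let $r\ge1$, and let $u\ge0$ be subharmonic on $Q(x,r)$ for positive conductances $c$. Then
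\[
u(x)\le C\,\Theta^{\kappa}\,r^{-d}\sum_{y\in Q(x,r)}u(y),
\qquad
\Theta:=1+\Big(r^{-d}\sum_{e\subset Q(x,r)}\big(c(e)^{2d}+c(e)^{-2d}\big)\Big)^{1/(2d)} .
\]
\end{lemma}

\begin{proof}
Write $\|v\|_{p,a}=(r^{-d}\sum_{Q(x,a)}|v|^p)^{1/p}$. Put $p=4d/(2d-1)$ and $\rho=(2d-1)/(2d-3)$. We claim that for $v\ge0$ subharmonic on $Q(x,r)$ and $0<a<a'\le r$,
\begin{equation}\label{e:step}
\|v\|_{\rho p,a}\le C\,\Theta\Big(\frac r{a'-a}\Big)^{d}\|v\|_{p,a'} .
\end{equation}
If $a'-a<3$, this holds because $\|v\|_{\rho p,a}\le r^d\|v\|_{p,a}$. Otherwise take $\zeta$ equal to $1$ on $Q(x,a)$ and to $0$ outside $Q(x,a'-1)$, with $|\nabla\zeta|\le2/(a'-a)$. Then
\[
\cE(\zeta v)=\cE(v,\zeta^2v)+\sum_{e=yz}c(e)\,v(y)v(z)\,|\nabla\zeta(e)|^2
\le\frac{C\,\Theta\,r^d}{(a'-a)^2}\,\|v\|_{p,a'}^2 ,
\]
by subharmonicity and H\"older's inequality. Let $s=4d/(2d+1)$, whose Sobolev conjugate is $\rho p$. The Sobolev inequality on $\Z^d$ and H\"older's inequality give
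\[
\|v\|_{\rho p,a}^2\le Cr^2\Big(r^{-d}\sum_e|\nabla(\zeta v)(e)|^s\Big)^{2/s}\le C\,\Theta\,r^{2-d}\,\cE(\zeta v).
\]
This proves \eqref{e:step}.

The functions $u^{\rho^i}$ are subharmonic by Jensen's inequality. Applying \eqref{e:step} to them, with the radii $a+2^{-i}(a'-a)$, $i\ge0$, yields for some $\kappa'=\kappa'(d)$
\[
\max_{Q(x,a)}u\le\big(C\Theta r/(a'-a)\big)^{\kappa'}\|u\|_{p,a'} .
\]
Let $u_i$ be the maximum of $u$ on $Q(x,(1-2^{-i-1})r)$. The last display implies
$u_i\le(C2^i\Theta)^{\kappa'}u_{i+1}^{1-1/p}\|u\|_{1,r}^{1/p}$.
The sequence $u_i$ is bounded, so iterating gives $u_0\le C\Theta^{\kappa'p}\|u\|_{1,r}$.
\end{proof}

\begin{lemma}\label{lem:green}
There exists $\beta_0(d)$ such that for $\beta\ge\beta_0$, all wired sets $W$, all $x,y\in\Z^d$ and all $a\in W$,
\[
\Ef_W\big[G(x,y)^4\big]\le C\,\Gamma(x-y)^4,\qquad \Prob_W[\,x\conn a\,]\le C\,\Gamma(x-a).
\]
\end{lemma}

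\begin{proof}
Choose $\beta_0$ so that Lemma \ref{lem:mom} applies with some $m\ge32\kappa+4d+16$. By Jensen's inequality, the variable $\Theta$ of any cube then satisfies $\Ef_W[\Theta^{16\kappa}]\le C$.

Let $Q$ be a cube of radius $r\ge0$. For unit conductances, the current with source $\one_Q$ flowing to infinity has energy at most $C(1+r)^{d+2}$. By \eqref{e:thomson} and Minkowski's inequality, $(\one_Q,G\one_Q)$ has $L^8$ norm at most $C(1+r)^{d+2}$. The case $r=0$ proves the first claim when $|x-y|<3$, because $G(x,y)\le G(x,x)$.

Otherwise let $r=\lfloor|x-y|/3\rfloor$, $Q=Q(x,r)$ and $Q'=Q(y,r)$. In each variable, $G$ is nonnegative and subharmonic off the diagonal. Using Lemma \ref{lem:moser} in both variables, and then positive definiteness,
\[
G(x,y)\le C(\Theta_Q\Theta_{Q'})^\kappa\,r^{-2d}\big[(\one_Q,G\one_Q)+(\one_{Q'},G\one_{Q'})\big].
\]
The first claim follows from H\"older's inequality. The second follows from the first and \eqref{e:hit}.
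\end{proof}

From now on $\beta_0$ is the constant of Lemma \ref{lem:green}.

\subsection{The conductance martingale}\label{sec:mart}

In this subsection $\beta>0$ is arbitrary, $o\in V$, and $\Delta=2d$. Let $U=I\cup T_o$, viewed as an induced subgraph of $\Z^d$ with unit conductances. Write $\st(\cdot)$ for the number of spanning trees, and $U/A$ for $U$ with the set $A$ identified to one vertex.

Given $U$ and the event $\{o\notin I\}$, the restriction of $F$ to $U$ is a uniform spanning tree of $U/(W\cup\{o\})$. This is a finite-volume form of the resampling property of \cite{HH}. We write $P^U$ and $E^U$ for this conditional law and its expectation.

We explore $\cT$ as follows. Let $S_0=\{o\}$ and $U_0=U$. At time $k$, an edge of $U_k$ is \emph{active} if it joins $S_k$ to a vertex outside $S_k\cup W$. Let $e_k$ be the first active edge in a fixed order, and let $y_k$ be its endpoint outside $S_k$. If $e_k\in F$, add $y_k$ to $S_k$. Otherwise delete $e_k$ from $U_k$. This defines $S_{k+1}$ and $U_{k+1}$. The process is frozen at the first time $\tau$ with no active edge. Thus $S_\tau=\cT$ and $\tau\le\Delta|\cT|$.

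Let $(\cF_k)$ be the filtration of the exploration. Let $M_k$ be the effective conductance between $S_k$ and $W$ in $U_k$. Note that $M_\tau$ is the number of edges between $\cT$ and $W$. For $k<\tau$, put $v_k=P^U[\,y_k\in I\mid\cF_k\,]$.

\begin{lemma}\label{lem:mart}
Under $P^U$, the process $M$ is a nonnegative martingale with $M_0\le\Delta$ and $|M_{k+1}-M_k|\le\Delta$. On $\{k<\tau\}$,
\begin{equation}\label{e:var}
E^U\big[(M_{k+1}-M_k)^2\,\big|\,\cF_k\big]\ge v_k^4 .
\end{equation}
Moreover,
\begin{equation}\label{e:start}
\E_W[\,M_0;\,o\notin I\,]=\beta^{-1}\,\Prob_W[\,o\in I\,].
\end{equation}
\end{lemma}

\begin{proof}
The martingale property is due to Morris \cite{M}, and we recall why it holds. By Kirchhoff's formula,
\[
M_k=\frac{\st(U_k/S_k/W)}{\st(U_k/(S_k\cup W))},
\]
where in the numerator $S_k$ and $W$ are identified to two different vertices. The numerator and the denominator are each the sum of their values for the two outcomes of step $k$. The probability of an outcome is the ratio of its denominator to the present one. If the denominator of an outcome vanishes, so does its numerator. Hence $M$ is a martingale.

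By Dirichlet's principle, deleting an edge lowers the conductance by at most $1$, and adding a vertex to $S_k$ raises it by at most $\Delta$.

Let $f$ be the potential in $U_k$ that is $0$ on $S_k$ and $1$ on $W$. Wilson's algorithm gives $f(y_k)=v_k$. Let $g$ be the Green's function of $U_k$ killed on $S_k\cup W$, and put $r=g(y_k,y_k)$. By Kirchhoff's formula, $r=P^U[e_k\in F\mid\cF_k]\le1$. If $e_k\in F$, the new potential is $f-v_k\,g(\cdot,y_k)/r$, and its energy is $M_k+v_k^2/r$. The left side of \eqref{e:var} is therefore at least $r\,(v_k^2/r)^2\ge v_k^4$.

Finally, fix $U$ and the forest outside $U$. The configurations with $o\in I$ correspond to the spanning trees of $U/W$. Those with $o\notin I$ correspond to the spanning trees of $U/(W\cup\{o\})$, and have one edge fewer. So the first kind has $\beta M_0$ times the total weight of the second, which gives \eqref{e:start}.
\end{proof}

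For $\lambda>0$ we let $\sigma=\sigma_\lambda=\inf\{k\ge0:M_k\ge\lambda\}$. Up to and including time $\sigma$, the martingale is at most $\lambda+\Delta$.

\section{Upper bound on unrooted trees}\label{sec:ub}

In this section $d\ge4$. For $t\ge1$, put $\ell(t)=\log(et)$ if $d=4$, and $\ell(t)=1$ if $d\ge5$.

\begin{theorem}\label{thm:ub}
Let $\beta\ge\beta_0$. For all wired sets $W$ and all $n\ge1$,
\[
\Prob_W[\,|\cT|\ge n\,]\le C\,n^{-1/2}\,\ell(n)^{17/2}.
\]
\end{theorem}

The proof compares two estimates on $\partial\cT$. The first says that edges of $\partial\cT$ use up the quadratic variation of the martingale, so there cannot be many of them. The second says that they are common. Both are trivial if $o\in W$, so we assume $o\in V$ in their proofs.

\begin{proposition}\label{prop:few}
For all $\beta>0$, all wired sets $W$, all $N\ge1$ and all $\delta\in(0,1]$,
\[
\E_W\big[\,|\partial\cT|;\ |\cT|\le N\,\big]\le\Delta\delta\,\E_W|\cT|+C\,\delta^{-3}N^{1/2}.
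\]
\end{proposition}

\begin{proof}
We work under $P^U$ and take $\lambda=N^{1/2}$. Every edge between $\cT$ and $I\setminus W$ is examined exactly once, so
\[
|\partial\cT|=M_\tau+\sum_{k<\tau}\one_{y_k\in I}.
\]
We have $E^U[M_\tau]=M_0$ and $P^U[\sigma<\tau]\le M_0/\lambda$. On $\{|\cT|\le N\}$ the sum is at most $\Delta N$. Therefore
\[
E^U\big[\,|\partial\cT|;\,|\cT|\le N\,\big]\le M_0+\frac{\Delta NM_0}{\lambda}+E^U\Big[\sum_{k<\sigma\wedge\tau}v_k\Big].
\]
Now use $v_k\le\delta+\delta^{-3}v_k^4$. The first part contributes at most $\delta E^U[\tau]\le\Delta\delta\,E^U|\cT|$. For the second, \eqref{e:var} gives
\[
E^U\Big[\sum_{k<\sigma\wedge\tau}v_k^4\Big]\le E^U\big[M_{\sigma\wedge\tau}^2\big]\le(\lambda+\Delta)M_0 .
\]
Since $M_0\le\Delta$, averaging over $U$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:many}
Let $\beta\ge\beta_0$. For all wired sets $W$ and all $R\ge1$,
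\[
\E_W|\cT\cap Q_R|\le\tfrac14\,\E_W|\cT|+C\,\ell(R)^2\,\E_W|\partial\cT| .
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be a self-avoiding path in $V$ from $o$ to a vertex $w$, and let $A_\gamma=\{\gamma\subset F,\ o\notin I\}$. By Lemma \ref{lem:hull} with $K=W\cup\{o,w\}$, given $A_\gamma$ the forest $F\setminus\gamma$ has law $\Prob_{W\cup\gamma}$.

Consider the network of the wired set $W\cup\gamma$. Let $f$ be the potential that is $0$ on $\gamma$ and $1$ on $W$. For $y\in\gamma$ we have $\psi_y=1$, so the current through $y$ is
\[
J_y=\sum_{z\sim y}\psi_zf(z).
\]
Let $N_y$ be the number of neighbours of $y$ in $I$. Then \eqref{e:hit} gives
\begin{equation}\label{e:JN}
\Ef_{W\cup\gamma}[J_y]=\E_W[\,N_y\mid A_\gamma\,].
\end{equation}

Let $\widetilde G$ be the Green's function of the same conductances, killed on $W$ only. The function $1-f$ vanishes on $W$, and on $V$ its Laplacian is $J\one_\gamma$. Evaluating it at $w$ gives the last exit identity
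\begin{equation}\label{e:last}
1=\sum_{y\in\gamma}\widetilde G(w,y)\,J_y .
\end{equation}
The proof of Lemma \ref{lem:green} used only moment bounds on the conductances, so its first bound applies to $\widetilde G$. Together with $J_y\le\sum_{z\sim y}\psi_z$, this yields
$\Ef_{W\cup\gamma}[J_y\,\widetilde G(w,y)^2]\le C\,\Gamma(w-y)^2$.
For $t>0$, insert the inequality $\widetilde G\le t\Gamma+\widetilde G^2/(t\Gamma)$ in \eqref{e:last} and take expectations. By \eqref{e:JN},
\[
1\le\sum_{y\in\gamma}\Gamma(w-y)\,\E_W\big[\,tN_y+C/t\,\big|\,A_\gamma\,\big].
\]
Multiply by $\Prob_W[A_\gamma]$, and sum over $\gamma$ and over $w\in Q_R$. Writing $B_{y,w}$ for the event that $w\in\cT$ and $y$ lies on the path of $F$ from $o$ to $w$, we obtain
\begin{equation}\label{e:sum}
\E_W|\cT\cap Q_R|\le\sum_y\sum_{w\in Q_R}\Gamma(w-y)\,\E_W\big[\,tN_y+C/t;\ B_{y,w}\,\big].
\end{equation}

We next remove the branch from $y$ to $w$, as in a tree-graph inequality \cite{AN}. Fix $z\sim y$, and condition on $F_K$ with $K=W\cup\{o,y,z\}$. This determines the event $\{y\in\cT,\,z\in I\}$. On that event, the part of $\overline K$ in $\cT$ is the path from $o$ to $y$, so $B_{y,w}$ requires that $w\conn y$ in $F\setminus F_K$. Lemmas \ref{lem:hull} and \ref{lem:green} give
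\[
\Prob_W[\,B_{y,w},\ z\in I\,]\le C\,\Gamma(w-y)\,\Prob_W[\,y\in\cT,\ z\in I\,].
\]
The same argument with $K=W\cup\{o,y\}$ gives $\Prob_W[B_{y,w}]\le C\,\Gamma(w-y)\,\Prob_W[y\in\cT]$.

For every $y$ we have $\sum_{w\in Q_R}\Gamma(w-y)^2\le C\ell(R)$. Thus \eqref{e:sum} implies
\[
\E_W|\cT\cap Q_R|\le C\,\ell(R)\big(t\,\E_W|\partial\cT|+t^{-1}\E_W|\cT|\big).
\]
It remains to take $t=4C\ell(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ub}]
We use a ghost field \cite{AB}. For $h>0$, put
\[
\chi(h)=\E_W\big[\,|\cT|\,e^{-h|\cT|}\,\big]\le|V| .
\]
Let $\cG$ contain each vertex of $V$ with probability $1-e^{-h}$, independently of each other and of $F$. Let $K=W\cup\cG$. Given $\cG$ and $F_K$, the forest $F\setminus F_K$ has law $\Prob_{\overline K}$. Let $\cT'$ and $\partial\cT'$ be defined for this forest and the wired set $\overline K$. Then $\cT'=\cT$ if $\cT\cap\cG=\emptyset$, and $\cT'=\emptyset$ otherwise. Hence
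\begin{equation}\label{e:ghost}
\E|\cT'|=\chi(h),\qquad
\E\big[\,|\cT'|;\,|\cT'|>N\,\big]=\E_W\big[\,|\cT|e^{-h|\cT|};\,|\cT|>N\,\big]\le e^{-hN/2}\chi(h/2).
\end{equation}

Let $h\le1$, and write $\ell_h=\ell(1/h)$. If $|\cT'|\le h^{-2}$, then $\cT'\subset Q_{h^{-2}}$. Also $ke^{-hk}\le C$ for $k>h^{-2}$. Proposition \ref{prop:many}, applied conditionally with $R=h^{-2}$, therefore gives
\[
\tfrac34\chi(h)\le C_1\ell_h^2\,\E|\partial\cT'|+C_1
\]
for some $C_1\ge1$. By Proposition \ref{prop:few}, \eqref{e:ghost} and the bound $|\partial\cT'|\le\Delta|\cT'|$,
\[
\E|\partial\cT'|\le\Delta\delta\,\chi(h)+C\delta^{-3}N^{1/2}+\Delta e^{-hN/2}\chi(h/2).
\]
Choose $\delta=(4\Delta C_1\ell_h^2)^{-1}$ and $N=A\ell_h/h$, where $A\ge1$. With $C$ independent of $A$, we obtain
\[
\chi(h)\le CA^{1/2}\,\ell_h^{17/2}\,h^{-1/2}+C\ell_h^2\,e^{-A\ell_h/2}\,\chi(h/2).
\]

Let $X=\sup_{0<h\le1}h^{1/2}\ell_h^{-17/2}\chi(h)$, which is finite. Since $1\le\ell_h$ and $\ell_{h/2}\le2\ell_h$, we can fix $A$, independently of $W$, so large that the last display gives $X\le CA^{1/2}+X/2$. Hence $X\le C$, and
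\[
(1-e^{-1})\,\Prob_W[\,|\cT|\ge n\,]\le\E_W\big[1-e^{-|\cT|/n}\big]=\int_0^{1/n}\chi(h)\,dh\le Cn^{-1/2}\ell(n)^{17/2}.\qedhere
\]
\end{proof}

\section{Lower bound on unrooted trees}\label{sec:lb}

The lower bound uses only that the martingale has bounded increments. It therefore holds for every $\beta$.

\begin{theorem}\label{thm:lb}
Let $\beta>0$ and $n\ge1$. If $\dist(o,W)\ge n$, then
\[
\Prob_W[\,|\cT|\ge n\,]\ge\frac{\Prob_W[\,o\in I\,]}{5\beta\Delta^{3/2}}\,n^{-1/2}.
\]
\end{theorem}

\begin{proof}
We work under $P^U$. Let $\tau'=\tau\wedge\inf\{k:|S_k|\ge n\}$, so that $\tau'\le\Delta n$. If $|\cT|<n$, then $\tau'=\tau$ and $\cT$ has no neighbour in $W$, so $M_{\tau'}=0$. Take $\lambda=(2\Delta^3n)^{1/2}$. By optional stopping,
\begin{equation}\label{e:os}
M_0=E^U[M_{\sigma\wedge\tau'}]\le(\lambda+\Delta)\,P^U[\,|\cT|\ge n\,]+E^U\big[\,M_\sigma;\ \sigma\le\tau',\ |\cT|<n\,\big].
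\end{equation}

On $\{\sigma\le\tau'\}$, the conditional variance of $M_{\tau'}-M_\sigma$ given $\cF_\sigma$ is at most $\Delta^3n$. The event $\{|\cT|<n\}$ forces this difference to be at most $-\lambda$. By Chebyshev's inequality, its conditional probability is at most $1/2$. So the last term of \eqref{e:os} is at most $M_0/2$, and
\[
P^U[\,|\cT|\ge n\,]\ge\frac{M_0}{2(\lambda+\Delta)}\ge\frac{M_0}{5\Delta^{3/2}n^{1/2}} .
\]
Averaging over $U$ and using \eqref{e:start} completes the proof.
\end{proof}

\section{From the wired gas to Gibbs measures}\label{sec:gibbs}

Let $\Prob$ be a Gibbs measure, and let $\Lambda$ be a finite cube. Let $W_\Lambda$ be the union of $\Lambda^c$ and all paths of $F$ that join distinct vertices of $\Lambda^c$.

\begin{lemma}\label{lem:gibbs}
(i) Given $W_\Lambda$, the set of edges of $F$ meeting $\Lambda\setminus W_\Lambda$ has law $\Prob_{W_\Lambda}$. Its unrooted trees are exactly the trees of $F$ contained in $\Lambda$.

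(ii) If $\Prob$ is translation-invariant, then $\Prob[\,W_\Lambda\cap Q_r\ne\emptyset\,]\to0$ as $\Lambda\uparrow\Z^d$, for every $r$.
\end{lemma}

\begin{proof}
(i) Consider the gas on a finite subgraph that contains $\Lambda$ well inside, with any boundary condition. The proof of Lemma \ref{lem:hull} applies, with $K$ the set of vertices outside $\Lambda$. The resulting statement involves only the edges meeting $\Lambda$, so it passes to mixtures and weak limits. For the second claim, note that every vertex of $W_\Lambda$ is joined to $\Lambda^c$ in $F$.

(ii) Halberstam and Hutchcroft \cite{HH} proved that for every $d$ and $\beta$, under every translation-invariant Gibbs measure, all infinite trees are almost surely one-ended. That is, no vertex starts two different infinite self-avoiding paths. The events $\{z\in W_\Lambda\}$ decrease as $\Lambda$ grows, and on their intersection $z$ starts two such paths.
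\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By Lemma \ref{lem:gibbs}(i) and Theorem \ref{thm:lb},
\[
\Prob[\,n\le|T_o|<\infty\,]\ge\frac{\Prob[\,T_o\not\subset\Lambda\,]-\Prob[\,\dist(o,W_\Lambda)<n\,]}{5\beta\Delta^{3/2}n^{1/2}} .
\]
Let $\Lambda\uparrow\Z^d$ and use Lemma \ref{lem:gibbs}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d\ge4$]
By Lemma \ref{lem:gibbs}(i), the probability $\Prob[\,|T_o|\ge n,\ T_o\subset\Lambda\,]$ is an average of the probabilities bounded in Theorem \ref{thm:ub}. Letting $\Lambda\uparrow\Z^d$ gives the upper bounds. In the same way, Lemma \ref{lem:mom} gives $\Prob[\,|T_o|=\infty\,]\ge1/2$. The lower bounds then follow from Theorem \ref{thm:all}.
\end{proof}

\section{Three dimensions}\label{sec:three}

In this section $d=3$, $\beta\ge\beta_0$, and $\Prob$ is a translation-invariant Gibbs measure. The exponent changes because every path of diameter $s$ in $\Z^3$ has capacity at least $cs/\log s$, which is nearly the capacity of a cube of side $s$.

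\subsection{Upper bound}

Let $2\le s<L$ be integers, and partition $\Z^3$ into \emph{cells}, the translates of $\{0,\dots,L-1\}^3$ by $L\Z^3$. Call a cell \emph{good} for a wired set $W$ if it contains a connected subset of $W$ of diameter at least $s$ in the supremum norm.

\begin{lemma}\label{lem:cells}
Let $Y$ be a finite union of cells that are good for $W$. Then
\[
\sum_{x,y\in Y}\Prob_W[\,x\conn y,\ x\notin I\,]\le C\,|Y|\,L^3s^{-1}\log s .
\]
\end{lemma}

\begin{proof}
Fix a good cell $Q\subset Y$, and write $k(x,e)=(1+\dist(x,e))^{-2}$. For $x\in Q$, send unit flow from $x$ to a uniformly chosen $z\in Q$, along a lattice path in $Q$ that stays within bounded distance of the segment $[x,z]$. The average flow $\varphi_x$ satisfies $|\varphi_x(e)|\le Ck(x,e)$.

Taking one point on each of $s$ consecutive coordinate planes, we find $a_1,\dots,a_s\in W\cap Q$ with $|a_i-a_{i'}|\ge|i-i'|$. Then $j_x=\varphi_x-s^{-1}\sum_i\varphi_{a_i}$ is a unit flow from $x$ to $W$ inside $Q$, and
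\[
\sum_{x\in Q}|j_x(e)|\le CL+\frac{CL^3}{s}\sum_{i=1}^sk(a_i,e).
\]
In three dimensions $\sum_ek(a,e)k(a',e)\le C(1+|a-a'|)^{-1}$. Hence
\begin{equation}\label{e:cong}
\sum_{e\subset Q}\Big(\sum_{x\in Q}|j_x(e)|\Big)^2\le CL^5+\frac{CL^6}{s^2}\sum_{i,i'}\frac1{1+|i-i'|}\le CL^6s^{-1}\log s .
\end{equation}

By \eqref{e:two} and \eqref{e:gauge}, the sum in the lemma equals $\beta^{-1}\Ef_W[(\rho,G\rho)]$, where $\rho=\psi\one_{Y\setminus W}$. Apply \eqref{e:thomson} to the flow $\sum_{x\in Y\setminus W}\psi_xj_x$. Lemma \ref{lem:mom} gives $\Ef_W[\psi_x\psi_{x'}/c(e)]\le C$ for all $x,x',e$. Thus each of the $|Y|/L^3$ cells contributes at most a constant times \eqref{e:cong}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main} for $d=3$]
Let $p_n=\Prob[\,n\le|T_o|<2n\,]$. Put $s=\lceil(4n)^{1/3}\rceil$ and $L=ms$, where $m$ is the least integer with $(m-2)^3\ge3\log_2n$. Call the points of $s\Z^3$ \emph{probes}. Let $\Lambda$ be a large cube that is a union of cells. We condition on $W=W_\Lambda$, and let $W'$ be the hull of $W\cup s\Z^3$ under $\Prob_W$.

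We first show that a cell in $\Lambda$ is unlikely to be bad for $W'$. It contains $(m-2)^3$ probes $x_1,x_2,\dots$ such that $Q(x_i,s)$ lies in the cell. Suppose that some $x_i$ is joined in $F$ to $W$ or to another probe. Every vertex of $W$ is connected to $\Lambda^c$ inside $W$. So $W'$ contains a path from $x_i$ to distance $s$, and the cell is good.

Reveal the hulls of $W\cup\{x_1,\dots,x_i\}$ one after another. By Lemmas \ref{lem:hull} and \ref{lem:mom}, each $x_i$ is joined to the previous hull with conditional probability at least $1/2$. Therefore
\begin{equation}\label{e:bad}
\Prob[\,\text{a given cell in $\Lambda$ is not good for }W'\,]\le2^{-(m-2)^3}\le n^{-3}.
\end{equation}

Now count the vertices that lie in trees contained in $\Lambda$ whose size is in $[n,2n)$. By translation invariance, the expected count is $(1-o(1))|\Lambda|\,p_n$ as $\Lambda\uparrow\Z^3$. We divide these trees into three kinds.

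The trees containing a probe contribute at most $2n\cdot|\Lambda|s^{-3}p_n\le|\Lambda|\,p_n/2$ in expectation. The trees meeting a bad cell contribute at most $2n\cdot n^{-3}|\Lambda|$, by \eqref{e:bad}. The remaining trees are unrooted trees for the wired set $W'$, and they lie in the union $Y$ of the good cells in $\Lambda$. The number of their vertices is at most $1/n$ times the number of pairs $x,y\in Y$ in a common unrooted tree. By Lemmas \ref{lem:hull} and \ref{lem:cells}, they contribute at most $Cn^{-1}|\Lambda|L^3s^{-1}\log s$.

Dividing by $|\Lambda|$ and letting $\Lambda\uparrow\Z^3$, we get
\[
p_n\le4n^{-2}+Cn^{-1}m^3s^2\log s\le Cn^{-1/3}(\log n)^2 .
\]
Summing this bound over $n,2n,4n,\dots$ completes the proof.
\end{proof}

\subsection{Lower bound}

\begin{lemma}\label{lem:vol}
For all integers $r\ge1$ we have $\E\big[\,|T_o\cap Q_{2r}|;\ |T_o|<\infty\,\big]\ge c\,r^2$.
\end{lemma}

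\begin{proof}
Let $W$ be a wired set disjoint from $Q_{2r}$, and let $f(z)=\min\{1,(2-|z|/r)_+\}$. Since $H$ is positive definite, \eqref{e:gauge} gives for every $t>0$
\[
(\one_{Q_r},H^{-1}\one_{Q_r})\ge2t\,(\one_{Q_r},\psi f)-t^2\beta\,\cE(f).
\]
By Lemma \ref{lem:mom}, the right side has expectation at least $t|Q_r|-Ct^2r$. Taking $t$ to be a small multiple of $r^2$, and using \eqref{e:two}, we find
\[
\sum_{x,y\in Q_r}\Prob_W[\,x\conn y,\ x\notin I\,]\ge c\,r^5 .
\]
Apply this with $W=W_\Lambda$ and let $\Lambda\uparrow\Z^3$. By Lemma \ref{lem:gibbs},
\[
\sum_{x\in Q_r}\E\big[\,|T_x\cap Q_r|;\ |T_x|<\infty\,\big]\ge c\,r^5 .
\]
The claim follows from translation invariance, since $Q_r\subset Q(x,2r)$ for $x\in Q_r$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main} for $d=3$]
The upper bound already proved implies that $\E[\,|T_o|;\,|T_o|<n\,]\le Cn^{2/3}(\log n)^2$. Lemma \ref{lem:vol} then gives
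\[
c\,r^2\le Cn^{2/3}(\log n)^2+|Q_{2r}|\;\Prob[\,n\le|T_o|<\infty\,].
\]
Take $r=\lceil An^{1/3}\log n\rceil$, with $A$ so large that the first term on the right is at most $cr^2/2$. Then
\[
\Prob[\,n\le|T_o|<\infty\,]\ge c\,r^{-1}\ge c\,n^{-1/3}(\log n)^{-1}.\qedhere
\]
\end{proof}

\end{document}
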